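\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Low Area and Minimal Hyperspheres in Pinched Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Lusternik--Schnirelmann theorem for minimal hypersurfaces in every dimension, under explicit curvature pinching. Let $M^{n+1}$ be closed and simply connected with sectional curvature at most $1$. If $\Ric\ge n-\frac25$, then $M$ contains at least $n+2$ smooth closed embedded minimal hypersurfaces. If $\Ric\ge n-\frac1{20n}$, they can be taken to be unknotted spheres. No symmetry, genericity or bound on derivatives of the curvature is assumed.
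\end{abstract}

\maketitle

\section{Introduction.}

By the theorem of Lusternik and Schnirelmann \cite{LS,Gr}, every Riemannian $2$-sphere contains three simple closed geodesics. Simon and Smith \cite{Sm} showed that every Riemannian $3$-sphere contains an embedded minimal $2$-sphere. After work of White \cite{W91} and of Haslhofer and Ketover \cite{HK}, Wang and Zhou \cite{WZ} found four such spheres when the metric is bumpy or has positive Ricci curvature. The numbers three and four are the Lusternik--Schnirelmann categories of the spaces of equators. The corresponding problem in higher dimensions is to decide which metrics on $S^{n+1}$ admit $n+2$ embedded minimal $n$-spheres.
\medskip

For $n\ge3$ there are two obstacles to finding even one. First, Almgren--Pitts theory \cite{P,SS} gives no control on topology, and the Simon--Smith theory has no known analogue. Second, when $n\ge7$ the hypersurfaces produced by min-max may be singular. For generic metrics the second difficulty has been overcome when $n=7$ \cite{CLS,LW}. In general dimension, White's perturbation theory \cite{W91} gives $n+2$ minimal spheres for metrics in a sufficiently small, unquantified, neighborhood of the round one.
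\medskip

Here we show that both obstacles disappear when the area is low compared with an upper curvature bound. Let $\sigma_n$ be the area of the unit $n$-sphere, and let
\[
\Lambda_k=\sigma_k\Big(\frac{k}{2\pi e}\Big)^{k/2}
\]
be the Gaussian density of the shrinking cylinder $S^k\times\R^{n-k}$. These numbers decrease strictly to $\sqrt2$, and $\Lambda_1<2$ \cite{St}. Throughout, $n\ge2$.

\begin{thm}\label{low}
Let $M^{n+1}$ be closed and simply connected with $\frac14<\sec\le1$. Let $V$ be a nonzero stationary integral $n$-varifold in $M$, of mass $A\sigma_n$. Then $A\ge1$, and the following hold.
\begin{enumerate}
\item If $A\le\sqrt2$, then $V$ is a smooth connected embedded hypersurface $\Sigma$ with multiplicity one.
\item If $A<\Lambda_k/\Lambda_n$ for some $1\le k\le n-1$, then $\Sigma$ is $k$-connected.
\item If in (2) either $k=n-1$, or $n\ge5$ and $k=\lfloor n/2\rfloor$, then $\Sigma$ bounds a smooth ball on each side.
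\end{enumerate}
\end{thm}

We call a hypersurface as in (3) an \emph{unknotted sphere}. It is diffeomorphic to the standard $S^n$ and isotopic to a small geodesic sphere. Combining Theorem \ref{low} with an efficient $(n+2)$-parameter sweepout, built from bisectors, we obtain our main result.

\begin{thm}\label{main}
Let $M^{n+1}$ be closed and simply connected, with
\[
\sec\le1\qquad\text{and}\qquad \Ric\ge n-c,\qquad 0\le c\le\tfrac25 .
\]
Then $M$ contains at least $n+2$ distinct smooth closed connected embedded minimal hypersurfaces of area less than $\frac43\sigma_n$. They can be chosen so that:
\begin{enumerate}
\item they are $k$-connected if $1\le k\le n/2$ and $c\le\frac1{40k}$;
\item they are unknotted spheres if $c\le\frac1{20n}$.
\end{enumerate}
\end{thm}

\begin{cor}
Every metric on $S^{n+1}$ with $1-\frac1{20n^2}\le\sec\le1$ admits at least $n+2$ embedded minimal $n$-spheres.
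\end{cor}

The constants for smoothness and for $k$-connectedness do not depend on the dimension. To our knowledge these are the first explicit curvature conditions that force the existence of a minimal hypersphere for all $n\ge3$, or of a smooth closed minimal hypersurface for all $n\ge7$. We settle the problem above only for pinched metrics, and we do not claim that the constants are optimal. When $n\ge7$, Theorem \ref{main} uses the recently announced Solomon--Yau theorem \cite{SY}, stated below as Theorem \ref{SYthm}. When $n\le6$ it is independent of that result.
\medskip

The topological argument has close predecessors for self-shrinkers. Colding, Ilmanen, Minicozzi and White \cite{CIMW} pushed a shrinker to one side by its first eigenfunction and studied the resulting monotone flow. Mramor and Wang \cite{MW} used an entropy bound, in place of a convexity assumption, to restrict the necks of such a flow. Hershkovits and White \cite{HW} applied the flow on both sides. For minimal hypersurfaces of the round sphere, area bounds of the type in Theorem \ref{low}(2) appear in work of Zhu \cite{Z}, and stronger ones under additional hypotheses in \cite{IW,BW}. Our two monotonicity formulas are comparison versions of those of Li and Yau \cite{LY} and of Huisken \cite{H}. The counting argument follows Marques and Neves \cite{MN}.
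\medskip

Section 2 states the results we quote. Theorem \ref{low} is proved in Section 3 and Theorem \ref{main} in Section 4. Section 5 discusses the limits of the method, and the numerical estimates are collected in an appendix.

\section{Preliminaries.}

\subsection{Comparison geometry}
Let $M^{n+1}$ be closed and simply connected with $\frac14<\sec\le1$. Then $M$ is homeomorphic to a sphere, and by Klingenberg's theorem its injectivity radius is at least $\pi$; see \cite{CE}. Given $o\in M$, put
\[
r=\dist(o,\cdot),\qquad z=\cos\big(\min\{r,\pi\}\big).
\]
The function $z$ is $C^1$ on $M$ and smooth on $\{r<\pi\}$. The Hessian comparison $\Hess r\ge\cot r\,(g-dr^2)$ gives
\begin{equation}\label{hess}
|\nabla z|^2=1-z^2\ \text{ on }M,\qquad \Hess z\le -z\,g\ \text{ on }\{r<\pi\}.
\end{equation}

We also use two consequences of lower curvature bounds. If $\Ric\ge n\delta>0$, then by Bishop's inequality the area element of any geodesic sphere of radius less than $\pi$ is at most $\delta^{-n/2}d\theta$, where $d\theta$ is the area element of the unit tangent sphere. If $\sec\ge\kappa^2>0$, then by Toponogov's theorem a triangle with minimizing sides has perimeter at most $2\pi/\kappa$. Its angles are at least those of the comparison triangle in the sphere of curvature $\kappa^2$.

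\subsection{Mean convex flow}
Let $K_0\subset M$ be a smooth compact domain with strictly mean convex boundary. Its level set flow is a decreasing family of compact sets $K_t$, which agrees with the classical flow until the first singular time. The measures $\mu_t=\mathcal H^n\llcorner\partial K_t$ form an integral Brakke flow \cite{W00}. In particular, for nonnegative $C^1$ functions $\phi$,
\begin{equation}\label{brakke}
\int\phi\,d\mu_{t}-\int\phi\,d\mu_0\le\int_0^t\!\!\int\big(\partial_t\phi+\vec H\cdot\nabla\phi-|\vec H|^2\phi\big)\,d\mu_s\,ds ,
\end{equation}
and $\vec H$ is normal almost everywhere. We need the following facts, which hold in all dimensions.

\begin{thm}\label{flow}
Let $K_t$ be as above.
\begin{enumerate}
\item \emph{(White \cite{W00,W03}; Haslhofer and Hershkovits \cite{HH}.)} All blow-up limits are convex. Every tangent flow at a singular point is a multiplicity one shrinking $S^j\times\R^{n-j}$ with $1\le j\le n$.
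\item \emph{(White \cite{W13}, given (1).)} Suppose that $j\ge m$ at every singular point. Then $(U\setminus K_t,\,U\setminus K_0)$ is $m$-connected for every $t>0$ and every open neighborhood $U$ of $K_0$.
\item \emph{(Ilmanen; see \cite{HW2}.)} If $\Ric\ge\lambda$ and $\Sigma$ is a smooth closed minimal hypersurface disjoint from $K_0$, then $\dist(K_t,\Sigma)\ge e^{\lambda t}\dist(K_0,\Sigma)$ as long as $K_t\neq\emptyset$.
\end{enumerate}
\end{thm}

In (2) we regard $U$ as the ambient manifold, which is harmless because the flow stays in $K_0$.

\subsection{Minimal cones}
The minimal Clifford hypersurface
\[
S^a\big(\sqrt{a/m}\big)\times S^b\big(\sqrt{b/m}\big)\subset S^{m+1},\qquad a+b=m,
\]
has area $\sigma_m\Lambda_a\Lambda_b/\Lambda_m$. This exceeds $\sqrt2\,\sigma_m$, since $\Lambda_b>\Lambda_m$ and $\Lambda_a>\sqrt2$.

\begin{thm}[\cite{SY}; \cite{MNW} for $m=2$]\label{SYthm}
Let $m\ge2$. A smooth closed connected minimal hypersurface of the unit sphere $S^{m+1}$ that is not totally geodesic has area at least that of the smallest minimal Clifford hypersurface. In particular its area exceeds $\sqrt2\,\sigma_m$.
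\end{thm}

\subsection{Min-max theory}
Let $\mathcal Z$ be the space of mod $2$ boundaries in $M$ with the flat topology. The boundary map from sets of finite perimeter to $\mathcal Z$ is a double cover, whose deck transformation takes a set to its complement. Let $\bar\lambda\in H^1(\mathcal Z;\Z_2)$ be the class of this cover.

A \emph{$p$-sweepout} is a map $\Phi$ from a finite simplicial complex to $\mathcal Z$ such that $\Phi$ and its mass $\mathbf M\circ\Phi$ are continuous and $\Phi^*\bar\lambda^p\ne0$. The associated varifolds $|\Phi(x)|$ then depend continuously on $x$. The \emph{$p$-width} is
\[
\omega_p=\inf_\Phi\ \max_x\ \mathbf M(\Phi(x)),
\]
where the infimum is over all $p$-sweepouts. One has $0<\omega_1\le\omega_2\le\cdots$.

\begin{thm}[Almgren--Pitts; see \cite{P,SS,MN,Li}]\label{minmax}
Let $\Phi_i$ be $p$-sweepouts with $\max\mathbf M\circ\Phi_i\to\omega_p$. After passing to a subsequence, there are points $x_i$ such that $|\Phi_i(x_i)|$ converges to a stationary integral varifold of mass $\omega_p$. If $n\le6$, the limit can be chosen to have smooth embedded support.
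\end{thm}

No bound on the dimensions of the domains is needed, since the restriction of a $p$-sweepout to the $p$-skeleton is again a $p$-sweepout.

\section{Proof of Theorem \ref{low}.}

The proof rests on two density estimates:
\begin{enumerate}
\item the density of $V$ is at most $A$ at every point;
\item if $\Sigma$ is pushed slightly to one side, then the Gaussian density at every singular point of the resulting flow is at most $\Lambda_nA+o(1)$.
\end{enumerate}
Both follow from the next lemma. We write $\nabla^\top$ and $\nabla^\perp$ for the components of the gradient tangent and normal to a varifold.

\begin{lem}\label{first}
Let $\mu$ be the weight measure of an integral $n$-varifold in $M$ whose first variation is given by $\vec H\in L^1(\mu)$. Then for every positive smooth function $f$ on $[-1,1]$,
\[
\int\Big(-nzf(z)+f'(z)|\nabla^\top z|^2+f(z)\,\vec H\cdot\nabla z\Big)\,d\mu\ge0 .
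\]
\end{lem}

\begin{proof}
Let $\chi$ be a cutoff with values in $[0,1]$, equal to $1$ on $[0,\pi-2\epsilon]$ and to $0$ on $[\pi-\epsilon,\infty)$, with $|\chi'|\le2/\epsilon$. The vector field $X=\chi(r)f(z)\nabla z$ is smooth. By \eqref{hess}, its tangential divergence is at most
\[
\chi(r)\big(-nzf+f'|\nabla^\top z|^2\big)+|\chi'(r)|\,f\sin r .
\]
The last term is bounded independently of $\epsilon$ and tends to zero pointwise. Since $\int(\operatorname{div}^\top X+\vec H\cdot X)\,d\mu=0$, letting $\epsilon\to0$ proves the inequality with the integral restricted to $\{r<\pi\}$. On $\{r\ge\pi\}$ the integrand equals $nf(-1)>0$.
\end{proof}

\subsection{Regularity of varifolds of low area}

\begin{prop}\label{static}
The density of $V$ satisfies $\Theta(V,o)\le A$ for every $o\in M$.
\end{prop}

\begin{proof}
Let $\mu$ be the weight measure of $V$. For $s\ge0$ put $D=\cosh s-z\sinh s$ and $f_s(z)=D^{-n}$. Then $f_s'\ge0$, and
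\[
-nzf_s+f_s'\,(1-z^2)=nD^{-n-1}(\sinh s-z\cosh s)=-\partial_sf_s .
\]
Since $|\nabla^\top z|^2\le1-z^2$ and $\vec H=0$, Lemma \ref{first} shows that $\int f_s\,d\mu$ is nonincreasing in $s$. At $s=0$ it equals $A\sigma_n$.

At distance $r=e^{-s}|y|$ from $o$ we have $e^{-ns}f_s\to(1+|y|^2/4)^{-n}$ as $s\to\infty$, locally uniformly in $y$. Passing to a tangent cone at $o$ therefore gives
\[
A\sigma_n\ge\Theta(V,o)\int_{\R^n}\big(1+|y|^2/4\big)^{-n}dy=\Theta(V,o)\,\sigma_n . \qedhere
\]
\end{proof}

The density of an integral stationary varifold is at least $1$ on its support, so $A\ge1$.

\begin{proof}[Proof of Theorem \ref{low}(1)]
All densities of $V$ are at most $\sqrt2$, and the same is true of its iterated tangent cones. Suppose that $V$ has a singular point. By Allard's theorem and Federer's dimension reduction \cite{Si}, some iterated tangent cone has the form $C\times\R^{n-m-1}$. Here $C\subset\R^{m+2}$ is a stationary hypercone that is smooth and of multiplicity one away from the origin, and is not a hyperplane.

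If $m=0$, then $C$ has at least three rays, so its density is at least $\frac32$. If $m\ge1$, the link of $C$ is connected, because any two closed minimal hypersurfaces of $S^{m+1}$ meet. For $m=1$ the link is then a great circle, which is impossible. For $m\ge2$ the density of $C$ exceeds $\sqrt2$ by Theorem \ref{SYthm}. Each case gives a contradiction.

Thus $V$ is smooth and embedded, with multiplicity one. Each component has area at least $\sigma_n$, so there is only one.
\end{proof}

\subsection{Estimation of Gaussian densities along the flow}

Fix $o\in M$ and $T>0$. For $t<T$ put $a=n(T-t)$ and
\begin{equation}\label{kernel}
\rho=\Big(\frac{ne^{a}}{4\pi\sinh a}\Big)^{n/2}\exp\Big(-\frac{n(\cosh a-z)}{2\sinh a}\Big).
\end{equation}
On the round sphere this is the kernel obtained from Huisken's by viewing a flow in $S^{n+1}$ as a flow in $\R^{n+2}$.

\begin{prop}\label{mono}
Let $K_t$ be a mean convex flow in $M$ with tangent flow $S^j\times\R^{n-j}$ at $(o,T)$. Then
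\[
\Lambda_j\le\int_{\partial K_0}\rho(\cdot,0).
\]
\end{prop}

\begin{proof}
Write $\rho=\exp(\alpha(t)+\beta(t)z)$, where
\[
\beta=\frac{n}{2\sinh a},\qquad \alpha=\frac n2\Big(\log\frac n{4\pi}+a-\log\sinh a-\coth a\Big).
\]
Since $da/dt=-n$, differentiation gives
\begin{equation}\label{ab}
\alpha'=-\beta^2(1+e^{-2a}),\qquad \beta'-n\beta=2\beta^2e^{-a}.
\end{equation}
For almost every $t$, Lemma \ref{first} with $f=\beta\rho$ gives
\[
0\le\int\rho\,\Big(-n\beta z+\beta^2(1-z^2)-\beta^2|\nabla^\perp z|^2+\beta\,\vec H\cdot\nabla^\perp z\Big)\,d\mu_t .
\]
We add this to the inner integral in \eqref{brakke} with $\phi=\rho$, and use \eqref{ab}:
\begin{align*}
\int\big(\partial_t\rho&+\vec H\cdot\nabla\rho-|\vec H|^2\rho\big)\,d\mu_t\\
&\le\int\rho\,\Big(\alpha'+(\beta'-n\beta)z+\beta^2(1-z^2)-|\vec H-\beta\nabla^\perp z|^2\Big)\,d\mu_t\\
&=-\int\rho\,\Big(\beta^2(z-e^{-a})^2+|\vec H-\beta\nabla^\perp z|^2\Big)\,d\mu_t\ \le\ 0 .
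\end{align*}
Hence $\int\rho\,d\mu_t\le\int\rho\,d\mu_0$ for $t<T$.

At distance $r=\sqrt{T-t}\,|y|$ from $o$ we have
\[
(T-t)^{n/2}\rho\to(4\pi)^{-n/2}e^{-|y|^2/4}\qquad\text{as }t\to T,
\]
locally uniformly in $y$. Along a sequence of scales producing the tangent flow, it follows that $\liminf\int\rho\,d\mu_t\ge\Lambda_j$.
\end{proof}

\subsection{Topology of hypersurfaces of low area}

\begin{proof}[Proof of Theorem \ref{low}(2) and (3)]
Since $\Lambda_k/\Lambda_n<\sqrt2$, part (1) applies. As $M$ is simply connected, $\Sigma$ divides it into two compact connected domains $\Omega_+$ and $\Omega_-$. Let $\Omega$ be either of them.
\medskip

Let $\varphi>0$ be the first eigenfunction of the Jacobi operator $L=\Delta+|\mathrm{II}|^2+\Ric(\nu,\nu)$ of $\Sigma$. Because $\Ric>0$, we have $L\varphi>0$. Push $\Sigma$ into $\Omega$ by the normal distance $\epsilon\varphi$. For small $\epsilon>0$ the result bounds a strictly mean convex domain $K^\epsilon_0$, and $\Omega\setminus K_0^\epsilon$ is a collar of $\Sigma$. By Theorem \ref{flow}(3) and the compactness of $M$, the flow $K_t^\epsilon$ becomes empty in finite time.

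As $\epsilon\to0$, the initial hypersurfaces converge smoothly to $\Sigma$, whose flow is static. By continuous dependence on initial data, the first singular time of $K^\epsilon_t$ tends to infinity. On the other hand, \eqref{kernel} shows that
\[
\rho(\cdot,0)\to\Big(\frac n{2\pi e}\Big)^{n/2}=\frac{\Lambda_n}{\sigma_n}\qquad\text{as }T\to\infty,
\]
uniformly on $M$ and uniformly in $o$. By Proposition \ref{mono}, every singularity $S^j\times\R^{n-j}$ of $K^\epsilon_t$ therefore satisfies
\[
\Lambda_j\le\Lambda_nA+o(1)\qquad\text{as }\epsilon\to0,
\]
with an error independent of the singular point. Fix $\epsilon$ so small that the right side is less than $\Lambda_k$. Then $j\ge k+1$ at every singular point. Theorem \ref{flow}(2), with $U$ the interior of $\Omega$ and $t$ past the extinction time, shows that
\begin{equation}\label{conn}
(\Omega_+,\Sigma)\ \text{ and }\ (\Omega_-,\Sigma)\ \text{ are $(k+1)$-connected.}
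\end{equation}

In particular both maps $\pi_1(\Sigma)\to\pi_1(\Omega_\pm)$ are isomorphisms. By van Kampen's theorem these groups are isomorphic to $\pi_1(M)$, so they are trivial. By excision, $H_i(M,\Omega_\pm)\cong H_i(\Omega_\mp,\Sigma)=0$ for $i\le k+1$. Since $M$ is a topological sphere, this gives
\begin{equation}\label{hom}
\widetilde H_i(\Omega_\pm)=0\qquad\text{for }i\le k .
\end{equation}
By the Hurewicz theorem the domains $\Omega_\pm$ are $k$-connected, and by \eqref{conn} so is $\Sigma$. This proves (2).
\medskip

Suppose that $k=n-1$. Then at the first singular time the tangent flow is a round sphere of multiplicity one. The hypersurfaces $\partial K^\epsilon_t$ are smooth and connected until that time, so shortly before it $K_t^\epsilon$ is a small, nearly round ball. The smooth flow is an isotopy. Hence $K_0^\epsilon$, and therefore $\Omega$, is diffeomorphic to a ball.

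Suppose finally that $n\ge5$ and $k=\lfloor n/2\rfloor$. For $i\ge k+1$ we have $n-i\le k$. Alexander duality and \eqref{hom} then give
\[
\widetilde H_i(\Omega_\pm)\cong\widetilde H^{\,n-i}(\Omega_\mp)=0 .
\]
So each $\Omega_\pm$ is a compact contractible manifold of dimension at least six with simply connected boundary. It is diffeomorphic to a ball by the $h$-cobordism theorem \cite{Mi}.
\end{proof}

\section{Application to Min-Max: Proof of Theorem \ref{main}.}

Let $M$ be as in Theorem \ref{main}. Each Ricci curvature is a sum of $n$ sectional curvatures, all at most $1$. Hence
\[
\sec\ge\kappa^2,\qquad\text{where }\ \kappa=\sqrt{1-c}\ge\sqrt{3/5},
\]
and the results of Section 3 apply. Put
\begin{equation}\label{B}
B=\frac{(1-c/n)^{-n/2}}{\sin(\kappa\pi/2)} .
\end{equation}
By Lemma \ref{num} in the appendix, $B<\frac43$.

\subsection{A sweepout of low area}

\begin{prop}\label{sweep}
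We have $\omega_{n+2}\le B\sigma_n$.
\end{prop}

\begin{proof}
Fix $o\in M$. For a unit vector $v\in T_oM$ let
\[
p=\exp_o(\pi v/2),\qquad q=\exp_o(-\pi v/2).
\]
Since the injectivity radius is at least $\pi$, we have $\dist(p,q)=\pi$. Write $d_p$ and $d_q$ for the distance functions. If $d_p(x)\le d_q(x)$, the perimeter bound gives $2d_p(x)+\pi\le2\pi/\kappa$. Thus
\begin{equation}\label{cell}
d_p(x)\le d_q(x)\quad\Longrightarrow\quad d_p(x)\le\pi\Big(\frac1\kappa-\frac12\Big)<\frac{4\pi}5 .
\end{equation}
In particular $d_p$ and $d_q$ are both smooth near the bisector $\Gamma_v=\{d_p=d_q\}$.

Let $x\in\Gamma_v$, and let $\gamma$ be the angle between $\nabla d_p$ and $\nabla d_q$ at $x$. Comparison with an isosceles spherical triangle gives
\[
\sin\frac\gamma2\ge\frac{\sin(\kappa\pi/2)}{\sin(\kappa d_p(x))}\ge\sin\frac{\kappa\pi}2 .
\]
So $\Gamma_v$ is a smooth hypersurface. Its unit normal $\nu$ in the direction of $\nabla d_p-\nabla d_q$ satisfies
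\begin{equation}\label{angle}
\nu\cdot\nabla d_p=\frac{1-\cos\gamma}{2\sin(\gamma/2)}=\sin\frac\gamma2\ge\sin\frac{\kappa\pi}2 .
\end{equation}

For a unit vector $\theta\in T_pM$, consider $d_p-d_q$ along $\exp_p(t\theta)$, $0\le t\le4\pi/5$. It is nondecreasing by the triangle inequality. It is negative at $t=0$, and positive at $t=4\pi/5$ by \eqref{cell}. Its derivative at a zero is positive by \eqref{angle}. Hence it has a unique zero $h(v,\theta)$, which depends smoothly on $(v,\theta)$. For $0\le s\le1$ define
\[
E(v,s)=\{d_p<d_q\}\cap\{d_p<4\pi s/5\}.
\]
For $s>0$, the boundary of $E(v,s)$ is the radial graph about $p$ of the Lipschitz function $\min\{h(v,\cdot),4\pi s/5\}$. Almost everywhere on this graph the normal is either $\nabla d_p$ or the vector $\nu$ in \eqref{angle}. The area element of a radial graph is that of the geodesic sphere divided by the radial component of the normal. Bishop's inequality with $\delta=1-c/n$ therefore gives
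\[
\mathbf M(\partial E(v,s))\le B\sigma_n .
\]

The graphing function depends continuously on $(v,s)$ in $C^0\cap W^{1,1}$, in any local trivialization of the unit tangent spheres. So $\Phi(sv)=\partial E(v,s)$ defines a continuous map, with continuous mass, on the closed unit ball of $T_oM\cong\R^{n+1}$. Here $\Phi(0)=0$. The sets $E(v,1)$ and $E(-v,1)$ are complementary up to a null set, so $\Phi$ descends to $\mathbb{RP}^{n+1}$. A diameter of the ball lifts to a path from a set to its complement. Hence $\Phi^*\bar\lambda$ is the generator of $H^1(\mathbb{RP}^{n+1};\Z_2)$, and $\Phi$ is an $(n+1)$-sweepout.
\medskip

To gain the last parameter we let $o$ vary. The construction above assigns sets $E(v,s)$, continuously and with the same mass bound, to every $v$ in the unit tangent bundle $UM$. More generally, it applies verbatim to every pair in
\[
P=\{(p,q)\in M\times M:\ \dist(p,q)\ge\pi\},
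\]
because \eqref{cell} remains true, and because $\dist(p,q)\le\pi/\kappa$ gives $\sin(\kappa\dist(p,q)/2)\ge\sin(\kappa\pi/2)$. Let $\tau(p,q)=(q,p)$. We claim that there is a finite complex $Y$ with a map to $P/\tau$ such that the class $w\in H^1(Y;\Z_2)$ of the induced double cover $\widetilde Y$ satisfies
\begin{equation}\label{index}
w^{n+1}\ne0 .
\end{equation}

Let $F$ be the space of all pairs of distinct points of $M$. Since $M$ is homeomorphic to $S^{n+1}$, the antipodal pairs define a map $S^{n+1}\to F$ that intertwines the antipodal map with $\tau$. It is therefore enough to find a continuous $\tau$-equivariant map $F\to P$, for then $Y=\mathbb{RP}^{n+1}$ satisfies \eqref{index}.

Assume first that the injectivity radius is strictly greater than $\pi$. If $0<\dist(p,q)\le\pi$, extend the unique minimizing geodesic from $p$ to $q$ equally at both ends until it has length $\pi$, and send $(p,q)$ to its endpoints. Leave all other pairs fixed. This map is continuous and equivariant, and it takes values in $P$.

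If the injectivity radius equals $\pi$, use the same map with $\pi$ replaced by a number $\ell<\pi$, both here and in the definition of $P$. For $\ell$ near $\pi$ the strict inequality in \eqref{cell} persists. The mass bound then holds with $\sin(\kappa\ell/2)$ in place of $\sin(\kappa\pi/2)$, and we let $\ell\to\pi$ at the end.

We thus have pairs $(p(\xi),q(\xi))$, depending continuously on $\xi\in S^{n+1}$, that are exchanged when $\xi$ is replaced by $-\xi$. Let $E(\xi,s)$ be the corresponding sets. The map $\Psi(s\xi)=\partial E(\xi,s)$ is defined on the closed unit ball of $\R^{n+2}$. Exactly as for $\Phi$, it descends to $\mathbb{RP}^{n+2}$ and pulls $\bar\lambda$ back to the generator. So $\Psi$ is an $(n+2)$-sweepout, and the proposition follows.
\end{proof}

\subsection{Counting the hypersurfaces}

Let $\mathcal S$ be the set of smooth closed connected embedded minimal hypersurfaces of $M$ with area at most $B\sigma_n$.

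For $p\le n+2$, the varifold given by Theorem \ref{minmax} has mass at most $B\sigma_n<\sqrt2\,\sigma_n$. By Theorem \ref{low}(1) it is an element of $\mathcal S$, with multiplicity one. When $n\le6$ its support is already known to be smooth, so this conclusion follows from Proposition \ref{static} alone, without Theorem \ref{SYthm}.

\begin{prop}\label{count}
The set $\mathcal S$ has at least $n+2$ elements.
\end{prop}

\begin{proof}
We may assume that $\mathcal S=\{\Sigma_1,\dots,\Sigma_N\}$ is finite. Each of $\omega_1,\dots,\omega_{n+2}$ is the area of some $\Sigma_j$, so it suffices to show that these numbers are distinct. Suppose that $\omega_p=\omega_{p+1}$ for some $p\le n+1$.

Choose disjoint open neighborhoods of $0,\Sigma_1,\dots,\Sigma_N$ in $\mathcal Z$ over which the double cover is trivial, and let $\mathcal U$ be their union. If $T_i\in\mathcal Z$ and $|T_i|\to|\Sigma_j|$ as varifolds, then every subsequential flat limit of $T_i$ is a mod $2$ cycle supported in $\Sigma_j$. By the constancy theorem it is $0$ or $\Sigma_j$. So, by compactness, there is $\eta>0$ such that
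\[
d(T):=\min_j\mathbf F\big(|T|,|\Sigma_j|\big)<2\eta\quad\Longrightarrow\quad T\in\mathcal U ,
\]
where $\mathbf F$ is the varifold metric.

Let $\Phi_i:X_i\to\mathcal Z$ be $(p+1)$-sweepouts with $\max\mathbf M\circ\Phi_i\to\omega_{p+1}$. Put $\lambda_i=\Phi_i^*\bar\lambda$ and $Z_i=\{d\circ\Phi_i<2\eta\}$. Then $\lambda_i$ vanishes on the open set $Z_i$. Subdivide $X_i$ so that $d\circ\Phi_i$ oscillates by less than $\eta$ on each simplex. Let $Y_i$ be the union of the closed simplices not contained in $Z_i$. Then $X_i=Y_i\cup Z_i$, and $d\circ\Phi_i\ge\eta$ on $Y_i$.

If $\lambda_i^p$ vanished on $Y_i$, it would vanish on an open regular neighborhood of $Y_i$. The relative cup product would then give $\lambda_i^{p+1}=0$ on $X_i$, which is false. So the restrictions $\Phi_i|_{Y_i}$ are $p$-sweepouts, and their maximal masses tend to $\omega_p$. By Theorem \ref{minmax} and the paragraph preceding the proposition, along a subsequence there are $x_i\in Y_i$ with $|\Phi_i(x_i)|\to|\Sigma_j|$ for some $j$. This contradicts $d\circ\Phi_i\ge\eta$ on $Y_i$.
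\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{count} gives $n+2$ hypersurfaces of area at most $B\sigma_n<\frac43\sigma_n$.

If $1\le k\le n/2$ and $c\le\frac1{40k}$, then $B<\Lambda_k/\Lambda_n$ by Lemma \ref{num}(2). The hypersurfaces are then $k$-connected by Theorem \ref{low}(2).

Suppose that $c\le\frac1{20n}$. For $n\ge5$ the preceding bound holds with $k=\lfloor n/2\rfloor$. For $n\le4$ we have $B<\Lambda_{n-1}/\Lambda_n$ by Lemma \ref{num}(3). In both cases Theorem \ref{low}(3) shows that the hypersurfaces are unknotted spheres.
\end{proof}

\section{Concluding Remarks.}

The lower Ricci bound was used to obtain strict quarter pinching and to estimate the widths. The same proof shows that a closed simply connected manifold with $\frac14<\sec\le1$ and $\omega_p\le\sqrt2\,\sigma_n$ contains $p$ smooth closed embedded minimal hypersurfaces. They can be taken to be unknotted spheres if $\omega_p/\sigma_n$ is below the threshold of Theorem \ref{low}(3).
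\medskip

The factor $\Lambda_n$ in the estimate $\Lambda_j\le\Lambda_nA+o(1)$ cannot be removed, because a perturbed equator shrinks to a round point. This factor is the reason our condition for spheres depends on the dimension while our condition for smoothness does not. We do not know whether $c$ in Theorem \ref{main}(2) can be chosen independently of $n$, or whether strict quarter pinching alone gives a minimal hypersphere.

\appendix

\section{The numerical estimates}

\begin{lem}\label{num}
Let $B$ be given by \eqref{B}, with $n\ge2$.
\begin{enumerate}
\item If $c\le\frac25$, then $B<\frac43$.
\item If $1\le k\le n/2$ and $c\le\frac1{40k}$, then $B<\Lambda_k/\Lambda_n$.
\item If $n\le4$ and $c\le\frac1{20n}$, then $B<\Lambda_{n-1}/\Lambda_n$.
\end{enumerate}
\end{lem}

\begin{proof}
The number $B$ increases with $c$ and decreases with $n$. For $n=2$ and $c=\frac25$, its numerator is $\frac54$ and its denominator is $0.9379\ldots>\frac{15}{16}$. This proves (1).

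Now let $c\le\frac1{40}$. Then $1-\kappa=c/(1+\kappa)\le0.51c$, so
\[
\sin\frac{\kappa\pi}2=\cos\frac{(1-\kappa)\pi}2\ge1-\frac{c^2}3 .
\]
Using $-\log(1-x)\le x/(1-x)$, we obtain
\begin{equation}\label{logB}
\log B\le\frac{c}{2(1-c/n)}+0.34\,c^2\le0.52\,c .
\end{equation}

Stirling's formula for $\Gamma(x+\frac12)$ states that, for $x>0$,
\[
-\frac1{24x}<\log\Gamma\big(x+\tfrac12\big)-\Big(x\log x-x+\tfrac12\log2\pi\Big)<-\frac1{24x}+\frac7{2880x^3}.
\]
Since $\Lambda_m=2\sqrt\pi\,(m/2e)^{m/2}/\Gamma(\frac{m+1}2)$, it follows that
\[
\frac1{12m}-\frac7{360m^3}<\log\frac{\Lambda_m}{\sqrt2}<\frac1{12m}.
\]
For $n\ge2k$ this gives
\[
\log\frac{\Lambda_k}{\Lambda_n}>\frac1{24k}-\frac7{360k^3}\ge\frac1{45k}>\frac{0.52}{40k},
\]
and (2) follows from \eqref{logB}.

For (3), the estimate \eqref{logB} gives $\log B\le0.026/n$. The exact values
\[
\Lambda_1=\sqrt{2\pi/e},\qquad\Lambda_2=\frac4e,\qquad\Lambda_3=2\sqrt\pi\Big(\frac3{2e}\Big)^{3/2},\qquad\Lambda_4=\frac{32}{3e^2}
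\]
show that $\log(\Lambda_{n-1}/\Lambda_n)$ exceeds $0.032$, $0.012$ and $0.00655$ for $n=2$, $3$ and $4$ respectively. Each of these is larger than $0.026/n$.
\end{proof}

\end{document}
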